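\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\eps}{\varepsilon}

\title[A Rokhlin--Sinai theorem for countable groups]{A Rokhlin--Sinai theorem and mixing of all orders for actions of arbitrary countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A35, 37A25, 37A15.}
\keywords{Pinsker $\sigma$-algebra; Rokhlin entropy; sofic entropy; sparse tail; multiple mixing.}

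\begin{document}

\begin{abstract}
We extend the Rokhlin--Sinai theorem, which describes the Pinsker $\sigma$-algebra as a tail, to free measure-preserving actions of every countably infinite group. An event belongs to the sparse tail of a partition $\alpha$ if, for every $p>0$, it is almost surely determined by the $\alpha$-name read on a Bernoulli percolation of density $p$. We prove that the sparse tail is always contained in the outer Pinsker $\sigma$-algebra of Rokhlin entropy, with equality for a generic two-set partition. We deduce that every free action is mixing of all orders relative to its outer Pinsker factor, and that completely positive outer Rokhlin entropy and completely positive sofic entropy each imply mixing of all orders. We also determine the groups over which all finite-valued factors of i.i.d.\ have trivial sparse tail, and we obtain Li--Yorke chaos simultaneously along several sequences.
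\end{abstract}
\maketitle

\section{Introduction}

A basic task of entropy theory is to find the independence that positive entropy forces. For one transformation this was done by Rokhlin and Sinai \cite{RS}: the Pinsker $\sigma$-algebra contains the remote past of every finite partition, and it equals the remote past of a suitable measurable partition. Thus completely positive entropy means that all these tails are trivial, and mixing of all orders follows. For amenable groups, Rudolph and Weiss \cite{RW} proved that completely positive entropy implies uniform mixing, hence mixing of all orders. Descriptions of entropy and of the Pinsker $\sigma$-algebra through random orders on an amenable group are given in \cite{AMR,DOWZ}.

Beyond amenable groups one works with sofic entropy \cite{B10,KL} or Rokhlin entropy \cite{S1}, and much less is known. Alpeev \cite{Al} showed that completely positive Rokhlin entropy implies weak mixing. Hayes \cite{H1,H2} and Seward \cite{S4} proved twofold mixing relative to the Pinsker factor, for sofic entropy and for outer Rokhlin entropy respectively. Their proofs go through the Koopman representation. This cannot detect higher orders, since Ledrappier's $\mathbb Z^2$-action \cite{Le} has Lebesgue spectrum and is not threefold mixing. The same example shows that the recently announced solution of Rokhlin's problem for one transformation \cite{OAI} has no analogue for general groups. As for characterizations, Austin and Burton \cite{AB} found a sufficient condition for completely positive sofic entropy, while Bowen \cite[Section 11.4]{B20} showed that uniform mixing is not sufficient over free groups.

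This leaves two problems. Is the Pinsker $\sigma$-algebra of an action of a general group a tail of some kind? Does completely positive entropy imply mixing of all orders? We answer both affirmatively. Our results have parallels in the work of Liu, Tan and Zhang \cite[Section 3]{LTZ} on random dynamical systems. They construct a partition whose remote past is the relative Pinsker $\sigma$-algebra, and they show that weak limits of averages along prescribed sequences are measurable with respect to this $\sigma$-algebra. Mycielski's theorem on the fibers then gives chaos. A general group has neither a past nor F{\o}lner sets, so that construction is unavailable. We replace the remote past by a percolation of vanishing density, and we build the partition from a random error-correcting code.

We now fix the setting. Throughout, $G$ is a countably infinite group with identity $e$. A \emph{system} $(X,\cX,\mu,G)$ is a measure-preserving action of $G$ on a standard probability space. It is \emph{free} if almost all stabilizers are trivial. Ergodicity is not assumed, functions are real-valued, and $\sigma$-algebras are taken modulo null sets. We regard a partition as a measurable map $\alpha$ from $X$ to a countable set. For $S\subset G$, let $\alpha^S$ be the $\sigma$-algebra generated by the maps $x\mapsto\alpha(gx)$, $g\in S$. Let $\mathbf P_k$ be the space of partitions $X\to\{0,\dots,k-1\}$ with the complete metric $\mu(\alpha\neq\alpha')$.

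Let $\PP_p$ be the law of the random subset of $G$ that contains each element independently with probability $p$. Given an invariant sub-$\sigma$-algebra $\cF$, the \emph{sparse tail} of a finite partition $\alpha$ relative to $\cF$ is
\[
\cT(\alpha|\cF)=\{A\in\cX:\ \text{for every }p\in(0,1),\ A\in\alpha^S\vee\cF\text{ for $\PP_p$-a.e. }S\}.
\]
Sparse tails have been considered in probability theory; see \cite[Section 4.2]{GP}. We write $\Pi(\cF)$ for the outer Pinsker $\sigma$-algebra of Rokhlin entropy relative to $\cF$ (see Section \ref{ss:pinsker}), and we omit $\cF$ when it is trivial. A system has \emph{completely positive outer entropy} if $\Pi$ is trivial.

Here is our version of the Rokhlin--Sinai theorem.

\begin{thm}\label{main1}
Let $(X,\cX,\mu,G)$ be a free system and $\cF$ an invariant sub-$\sigma$-algebra.
\begin{enumerate}[\rm(i)]
\item $\cT(\alpha|\cF)\subset\Pi(\cF)$ for every finite partition $\alpha$.
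\item For every $k\geq2$, the set of $\alpha\in\mathbf P_k$ with $\cT(\alpha|\cF)=\Pi(\cF)$ is a dense $G_\delta$.
\end{enumerate}
In particular, the following are equivalent:
\begin{enumerate}[\rm(a)]
\item the system has completely positive outer entropy;
\item every finite partition has trivial sparse tail;
\item $\lim_{p\to0}\int H(\alpha|\alpha^S)\,d\PP_p(S)=H(\alpha)$ for every finite partition $\alpha$.
\end{enumerate}
\end{thm}

Part (i) is close to Seward's percolation bound for Rokhlin entropy, and it can be derived from his result on Pinsker algebras of products with Bernoulli shifts \cite{S3}. We give a short direct proof. The main work is in (ii). One has to vary the partition there: over a non-amenable group a Bernoulli shift is a factor of a system of zero Rokhlin entropy \cite{B16}, and its base partition then lies in $\Pi$ but has trivial sparse tail.

A \emph{finite-valued factor of i.i.d.}\ is the process of a finite partition of the Bernoulli shift $[0,1]^G$. Galicza and Pete \cite[Section 4.2]{GP} record that such processes have trivial sparse tail when $G$ is amenable. They note that this is unknown for the invariant perfect matching of the $3$-regular tree, which is a factor of i.i.d.\ by \cite{LN}. Together with results of Seward \cite{S2}, Theorem \ref{main1} gives the following answer. It covers that example, since the tree is a Cayley graph of a sofic group.

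\begin{cor}\label{fiid}
All finite-valued factors of i.i.d.\ over $G$ have trivial sparse tail if and only if $G$ has free ergodic actions of arbitrarily large finite Rokhlin entropy. This holds for every sofic group.
\end{cor}

We turn to mixing. Sequences $(g_{1,n})_n,\dots,(g_{r,n})_n$ in $G$ are \emph{spreading} if $g_{i,n}g_{j,n}^{-1}$ eventually leaves every finite set whenever $i\neq j$. A system is \emph{mixing of all orders} if $\int\prod_if_i\circ g_{i,n}\,d\mu\to\prod_i\int f_i\,d\mu$ for all $r$, all such sequences and all bounded $f_i$.

\begin{thm}\label{main2}
Let $(X,\cX,\mu,G)$ be a free system, $\cF$ an invariant sub-$\sigma$-algebra and $\cP=\Pi(\cF)$. For $f_1,\dots,f_r\in L^\infty(\mu)$ and spreading sequences $(g_{i,n})_n$, put
\[
\Delta_n=\prod_{i=1}^rf_i\circ g_{i,n}-\prod_{i=1}^r\E(f_i|\cP)\circ g_{i,n}.
\]
Then $\|\E(\Delta_n|\cP)\|_2\to0$. If each of the $r$ sequences is injective, then also $\|\frac1N\sum_{n=1}^N\Delta_n\|_2\to0$.
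\end{thm}

The first assertion for $r=2$ is due to Seward \cite{S4}. For the second assertion with $r=1$, see \cite{LXX,LTZ} in the amenable case and \cite{Liu} in general.

Entropy can increase under factor maps, so completely positive entropy has several meanings. The next theorem treats those under which twofold mixing is proved in \cite{H1,S4}.

\begin{thm}\label{main3}
A system is mixing of all orders in each of the following cases:
\begin{enumerate}[\rm(a)]
\item it is free and has completely positive outer entropy;
\item every nontrivial factor is free and has positive Rokhlin entropy;
\item it is mixing and every nontrivial factor has positive Rokhlin entropy;
\item $G$ is sofic and, for some fixed sofic approximation, every nontrivial factor has positive sofic entropy.
\end{enumerate}
\end{thm}

Finally, positive entropy implies Li--Yorke chaos along any injective sequence. This was proved by Huang, Li and Ye \cite{HLY} for amenable groups and by Liu \cite{Liu} for sofic and Rokhlin entropy. Theorem \ref{main2} lets us prescribe the behavior along several sequences at once.

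\begin{thm}\label{main4}
Let $G$ act by homeomorphisms on a compact metric space $(X,d)$. Suppose that $G$ is sofic and the topological sofic entropy is positive, or that some invariant measure gives a free system of positive Rokhlin entropy. Let $(g_{1,n})_n,\dots,(g_{r,n})_n$ be spreading sequences, each tending to infinity. Then there are a Cantor set $K\subset X$ and $\delta>0$ with the following property. For all distinct $x,x'\in K$, all $I\subset\{1,\dots,r\}$ and all $\eps>0$, there are infinitely many $n$ with
\[
d(g_{i,n}x,g_{i,n}x')<\eps\quad(i\in I),\qquad d(g_{i,n}x,g_{i,n}x')>\delta\quad(i\notin I).
\]
\end{thm}

Section \ref{s:pre} collects the tools. In Section \ref{s:two} we show that sparse tails have zero entropy (Theorem \ref{zero}), and that sets of zero entropy can be recovered from sparse samples (Theorem \ref{code}). The results above are deduced in Section \ref{s:main}.

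\section{Preliminary}\label{s:pre}

In this section $(X,\cX,\mu,G)$ is a system and $\cF$ is an invariant sub-$\sigma$-algebra. We write $\cI$ for the $\sigma$-algebra of invariant sets.

\subsection{Relative Pinsker $\sigma$-algebra}\label{ss:pinsker}
Following \cite{S4}, the \emph{outer Rokhlin entropy} of $\mathcal C\subset\cX$ relative to $\cF$ is
\[
h(\mathcal C|\cF)=\inf\{H(\beta|\cF):\ \beta\text{ is a countable partition with }\mathcal C\subset\beta^G\vee\cF\}.
\]
The \emph{Rokhlin entropy} of the system is $h(\cX)$. We set $\Pi(\cF)=\{A\in\cX: h(\{A\}|\cF)=0\}$. The next lemma is standard. It shows that $\Pi(\cF)$ is the largest invariant $\sigma$-algebra of zero outer entropy relative to $\cF$.

\begin{lem}\label{approx}
A set $A$ belongs to $\Pi(\cF)$ if and only if for every $\eps>0$ there are a finite partition $\beta$, a finite set $W\subset G$ and $A'\in\beta^W\vee\cF$ with
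\[
H(\beta)<\eps\quad\text{and}\quad\mu(A\triangle A')<\eps.
\]
Moreover, $\Pi(\cF)$ is an invariant $\sigma$-algebra containing $\cF$, $\Pi(\Pi(\cF))=\Pi(\cF)$, and $h(\Pi(\cF)|\cF)=0$.
\end{lem}

\begin{proof}
Suppose that the criterion holds. Joining $\beta$ with $\{A\triangle A',X\setminus(A\triangle A')\}$ gives finite partitions $\beta'$ of arbitrarily small entropy with $A\in(\beta')^G\vee\cF$.

Conversely, let $A\in\beta^G\vee\cF$ with $H(\beta|\cF)\leq\eta<1$. At each $x$, list the atoms of $\beta$ in decreasing order of conditional probability given $\cF$, breaking ties by a fixed enumeration. Let $\gamma(x)\in\{1,2,\dots\}$ be the position of the atom containing $x$. Then $\gamma^G\vee\cF=\beta^G\vee\cF$. This atom has conditional probability at most $1/\gamma(x)$, so $\int\log\gamma\,d\mu\leq\eta$. Comparison with the distribution $\zeta(s)^{-1}n^{-s}$, $s=\eta^{-1/2}$, gives $H(\gamma)\leq\log\zeta(s)+s\eta$, which tends to $0$ with $\eta$. By the martingale theorem, the criterion is met by $\min(\gamma,m)$ for $m$ and $W$ large.

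The criterion is preserved by complements, finite unions, translations and limits in measure. So $\Pi(\cF)$ is an invariant $\sigma$-algebra, and it contains $\cF$. A set in $\Pi(\Pi(\cF))$ is close to a set in $\beta^W\vee\sigma(C_1,\dots,C_m)$ with $H(\beta)$ small and $C_j\in\Pi(\cF)$. Applying the criterion to each $C_j$ shows that it lies in $\Pi(\cF)$. Finally, let $(A_j)$ be dense in $\Pi(\cF)$, and choose $\beta_j$ with $H(\beta_j)<2^{-j}\eps$ and $A_j\in\beta_j^G\vee\cF$. The join of the $\beta_j$ has entropy less than $\eps$, hence is countable modulo null sets. Thus $h(\Pi(\cF)|\cF)\leq\eps$.
\end{proof}

\subsection{Sparse tails}
Since $\PP_p$ is invariant under right translations, $\cT(\alpha|\cF)$ is an invariant $\sigma$-algebra containing $\cF$. For $f\in L^2(\mu)$, the map $S\mapsto\E(f|\alpha^S\vee\cF)\in L^2(\mu)$ is Borel. Indeed, it is the limit of the maps $S\mapsto\E(f|\alpha^{S\cap W}\vee\cF)$ as the finite set $W$ increases to $G$.

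\begin{lem}\label{mart}
For every finite partition $\alpha$ and every $f\in L^2(\mu)$,
\[
\lim_{p\to0}\int\big\|\E(f|\alpha^S\vee\cF)-\E(f|\cT(\alpha|\cF))\big\|_2^2\,d\PP_p(S)=0.
\]
\end{lem}

\begin{proof}
Write $\cT=\cT(\alpha|\cF)$. Let $u=(u_g)_{g\in G}$ be independent and uniform on $(0,1]$. Put $S_p=\{g:u_g\leq p\}$ and $\mathcal S_p=\alpha^{S_p}\vee\cF$. For each $u$, the reverse martingale theorem shows that $\E(f|\mathcal S_p)$ converges in $L^2$, as $p\to0$, to $\varphi(u)=\E(f|\bigcap_p\mathcal S_p)$. Changing finitely many $u_g$ does not change $S_p$ for small $p$. By Kolmogorov's zero-one law, $\varphi(u)$ is almost surely one fixed function $\varphi$.

This function is almost surely $\mathcal S_p$-measurable for every $p$, so it is $\cT$-measurable. Since $\cT$ is countably generated modulo null sets, almost surely $\cT\subset\bigcap_p\mathcal S_p$. Hence $\varphi=\E(\varphi|\cT)=\E(f|\cT)$. Dominated convergence completes the proof.
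\end{proof}

For $A\in\cX$ we put
\[
\err_p(A,\alpha)=\int\inf\{\mu(A\triangle B):B\in\alpha^S\vee\cF\}\,d\PP_p(S).
\]
Thus $A\in\cT(\alpha|\cF)$ if and only if $\err_p(A,\alpha)=0$ for all $p$. This quantity is nonincreasing in $p$. It is the infimum, over finite $W\subset G$, of the same integral with $S\cap W$ in place of $S$. The latter is a $|W|$-Lipschitz function of $\alpha\in\mathbf P_k$, so $\err_p(A,\cdot)$ is upper semicontinuous.

\subsection{Percolation inside a free system}
We use a simple form of the random coloring argument of Ab\'ert and Weiss \cite{AW}.

\begin{lem}\label{simulate}
Suppose that the system is free. Let $W\subset G$ be finite, $q\in(0,1)$ and $\eta>0$. There is a random measurable set $Z\subset X$, taking finitely many values, such that $\Pr(x\in Z)=q$ for every $x$ and the following holds. For all $x$ outside a fixed set of measure less than $\eta$, the set $\{g\in W:gx\in Z\}$ has the law of $S\cap W$ under $\PP_q$.
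\end{lem}

\begin{proof}
Take a refining sequence of finite partitions that separates points. By freeness, one of them puts the points $gx$, $g\in W$, in distinct atoms for all $x$ outside a set of measure less than $\eta$. Include each atom of this partition in $Z$ independently with probability $q$.
\end{proof}

\subsection{Quoted results}
The following facts are needed only for Corollary \ref{fiid} and Theorems \ref{main3} and \ref{main4}. We write $h_\Sigma$ for entropy with respect to a sofic approximation $\Sigma$.
\begin{enumerate}[(F1)]
\item Sofic entropy is at most Rokhlin entropy \cite{B10,S3}. If $B$ is a Bernoulli shift over a finite base of Shannon entropy $H$, then $h_\Sigma(B)=H$ and $h_\Sigma(X\times B)=h_\Sigma(X)+H$ (see \cite[Section 8]{B10} and \cite{Au}).
\item Topological sofic entropy is the supremum of the sofic entropies of the invariant measures \cite{KL}.
\item If every nontrivial factor of a system has positive sofic entropy, then the system is mixing \cite{H1}.
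\item For a nontrivial mixing system there is a finite normal subgroup of $G$ that is the stabilizer of almost every point \cite{TD}.
\item If $G$ has free ergodic actions of arbitrarily large finite Rokhlin entropy, then every Bernoulli shift over $G$ has completely positive outer entropy. Otherwise the shift $[0,1]^G$ has zero Rokhlin entropy \cite{S2}.
\item If $Q$ is a nonempty perfect compact metric space and $R\subset Q\times Q$ is a dense $G_\delta$, then some Cantor set $K\subset Q$ satisfies $(x,x')\in R$ for all distinct $x,x'\in K$ \cite{My}.
\end{enumerate}

\section{Two Fundamental Theorems}\label{s:two}

Throughout this section $(X,\cX,\mu,G)$ is a free system and $\cF$ is an invariant sub-$\sigma$-algebra.

\subsection{Sparse tails have zero entropy}

\begin{thm}\label{zero}
For every finite partition $\alpha$ we have $\cT(\alpha|\cF)\subset\Pi(\cF)$.
\end{thm}

\begin{proof}
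Let $\alpha$ take values in $\{1,\dots,k\}$, let $A\in\cT(\alpha|\cF)$, and let $0<p<1/6$. Since $\err_p(A,\alpha)=0$, there are a finite $W\subset G$ and sets $A_T\in\alpha^T\vee\cF$, $T\subset W$, with
\[
\sum_{T\subset W}\PP_p(S\cap W=T)\,\mu(A\triangle A_T)<p.
\]
Take $Z$ from Lemma \ref{simulate} with $q=\eta=p$. Let $\beta$ equal $\alpha$ on $Z$ and $0$ off $Z$. Put $T(x)=\{g\in W:gx\in Z\}$ and $A'=\{x:x\in A_{T(x)}\}$. The set $T(x)$ and the values $\alpha(gx)$, $g\in T(x)$, can be read from $\beta^W$. Hence $A'\in\beta^W\vee\cF$.

The expectation of $\mu(Z)+\mu(A\triangle A')$ is at most $3p$, so this bound holds for some value of $Z$. For that value, $H(\beta)\leq H(3p,1-3p)+3p\log k$. Letting $p\to0$ and applying Lemma \ref{approx}, we get $A\in\Pi(\cF)$.
\end{proof}

\subsection{Recovery from sparse samples}
The next theorem says that a small change of any partition makes a given Pinsker set recoverable from a sparse sample. Storing information in a small perturbation of a partition goes back to Ornstein and Weiss \cite{OW}, and the code below is a random code in the sense of Shannon. The new difficulty is that we have no blocks on which to write. The decoder must also find the codewords without help.

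\begin{thm}\label{code}
Let $A\in\Pi(\cF)$, $k\geq2$, $\alpha\in\mathbf P_k$, $p\in(0,1)$ and $0<\delta\leq1/40$. For every $\eps>0$ there is $\alpha'\in\mathbf P_k$ with $\mu(\alpha'\neq\alpha)\leq2\delta$ and $\err_p(A,\alpha')<\eps$.
\end{thm}

A finite list of group elements will take the place of a F{\o}lner set. We choose it first.

\begin{lem}\label{sidon}
Let $f_1,\dots,f_N\in L^2(\mu)$ satisfy $\E(f_i|\cI)=0$ and $\|f_i\|_2\leq C$. There are $s_1,\dots,s_N\in G$ such that the elements $s_j^{-1}s_i$, $j<i$, are pairwise distinct and different from $e$, and
\[
\Big\|\sum_{i=1}^Nf_i\circ s_i\Big\|_2^2\leq N(C^2+1).
\]
\end{lem}

\begin{proof}
Suppose that $s_j$ has been chosen for $j<i$, and put $v=\sum_{j<i}f_j\circ s_j$. The distinctness condition only requires $s_i$ to avoid a finite set $K$. By the mean ergodic theorem, $0$ lies in the closed convex hull of $\{f_i\circ g:g\in G\}$. Take a finite convex combination $\sum_gc_gf_i\circ g$ of norm at most $1/(2\|v\|_2+1)$. As $G$ is infinite, some $g'$ satisfies $gg'\notin K$ whenever $c_g>0$. The function $\sum_gc_gf_i\circ(gg')$ has the same norm. Hence one of these elements $s_i=gg'$ satisfies $\langle v,f_i\circ s_i\rangle\leq1/2$. Then $\|v+f_i\circ s_i\|_2^2\leq\|v\|_2^2+C^2+1$.
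\end{proof}

\begin{proof}[Proof of Theorem \ref{code}]
The set $A$ is nearly determined by a partition $\beta$ that is rarely nonzero. We scatter rare centers over each orbit. Every site reports its $\beta$-value to the first center in a fixed list, and every center records its reports as a random codeword. There are five steps.

\medskip\noindent\textbf{Step 1.} We reduce the problem to the recovery of $\beta$.

Put $t=p\delta/200$. By Lemma \ref{approx}, there are a finite partition $\beta$, a nonempty finite $W\subset G$ and $A'\in\beta^W\vee\cF$ with
\[
H(\beta)<\min\{t/2,\ t\eps/9\}\quad\text{and}\quad\mu(A\triangle A')<\eps/3.
\]
Label the atoms of positive measure by $0,\dots,m$, with $0$ a largest one. Let $D=\{\beta\neq0\}$ and $\theta=\mu(D)$. Define $I=-\log\mu(\beta=b)$ on $\{\beta=b\}$ for $b\neq0$, and $I=0$ off $D$. Then $\int I\,d\mu\leq H(\beta)$ and $I\geq\log2$ on $D$, so $\theta\leq2H(\beta)\leq t$. By Markov's inequality, the invariant set
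\[
X_0=\{\E(I+1_D|\cI)\leq t\}
\]
satisfies $\mu(X\setminus X_0)\leq3H(\beta)/t<\eps/3$.

Put $\eps'=\eps/(3|W|)$. It suffices to find $\alpha'\in\mathbf P_k$ with $\mu(\alpha'\neq\alpha)\leq2\delta$, and $(\alpha')^S$-measurable partitions $\beta_S$ depending on finitely many coordinates of $S$, such that
\begin{equation}\label{goal}
\int\mu\big(X_0\cap\{\beta_S\neq\beta\}\big)\,d\PP_p(S)<\eps'.
\end{equation}
Indeed, $\beta_{Sg^{-1}}\circ g$ is then $(\alpha')^S$-measurable. Substitute it for $\beta\circ g$, $g\in W$, in the description of $A'$. By the invariance of $X_0$ and $\PP_p$, this gives $\err_p(A,\alpha')<\eps/3+\eps/3+|W|\eps'=\eps$.

\medskip\noindent\textbf{Step 2.} We choose the parameters.

Fix $L\geq1$ with $e^{-L}<\eps'/4$. For $0<q<\delta/2$ put
\[
N=\lceil L/q\rceil,\qquad M=\lfloor\delta/q\rfloor,\qquad\text{so that}\quad\delta/(2q)\leq M\leq N.
\]
We shall let $q\to0$. The constants implied by $O(\cdot)$ depend only on $p,\delta,\beta$ and $L$.

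For $1\leq i\leq N$, let $\kappa_i(0)=0$ and $\kappa_i(b)=-\log\mu(\beta=b)+qi$ for $b\neq0$. Then $0\leq\kappa_i\leq C$, where $C=\|I\|_\infty+L+1$. A \emph{message} is a word $a\in\{0,\dots,m\}^N$. Let $\cA$ be the set of messages with $\sum_i\kappa_i(a_i)\leq2t/q$. Then
\begin{equation}\label{count}
|\cA|\leq e^{2t/q}\sum_a e^{-\sum_i\kappa_i(a_i)}=e^{2t/q}\prod_{i=1}^N(1+\theta e^{-qi})\leq e^{(2t+\theta)/q}\leq e^{3t/q}.
\end{equation}
Put $f_i=(1-q)^{i-1}\kappa_i\circ\beta=(1-q)^{i-1}(I+qi\,1_D)$. Since $\sum_{i\geq1}(1-q)^{i-1}=\sum_{i\geq1}qi(1-q)^{i-1}=1/q$, we have
\begin{equation}\label{mean}
\sum_{i=1}^N\E(f_i|\cI)\leq t/q\quad\text{on }X_0.
\end{equation}
Choose $s_1,\dots,s_N$ by applying Lemma \ref{sidon} to the functions $f_i-\E(f_i|\cI)$.

\medskip\noindent\textbf{Step 3.} We define the encoder and the decoder.

Take four independent random objects: a point $x$ with law $\mu$, a set $\Lambda\subset G$ of \emph{centers} with law $\PP_q$, a \emph{sample} $S\subset G$ with law $\PP_p$, and a \emph{codebook} $w$. The codebook is a family of independent fair bits $w(a,i)$, indexed by all messages $a$ and $1\leq i\leq M$.

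The message $a(c)$ of an element $c\in G$ is given by
\[
a(c)_i=\begin{cases}\beta(s_icx)&\text{if }s_j^{-1}s_ic\notin\Lambda\text{ for all }j<i,\\0&\text{otherwise.}\end{cases}
\]
Define a coloring $y=y_{x,\Lambda}:G\to\{0,\dots,k-1\}$ as follows. If $s_i^{-1}g\in\Lambda$ for some $i\leq M$, take the least such $i$ and put $y(g)=w(a(s_i^{-1}g),i)$. Otherwise put $y(g)=\alpha(gx)$. These rules commute with right translations; in particular,
\begin{equation}\label{equiv}
y_{x,\Lambda}(gc)=y_{cx,\Lambda c^{-1}}(g).
\end{equation}

The decoder knows $w$, $S$ and $y|_S$. For $c\in G$ let $J(c)=\{i\leq M:s_ic\in S\}$. A pair $(c,a)$ is \emph{accepted} if $a\in\cA$, $|J(c)|\geq pM/2$, and $y(s_ic)+w(a,i)$ is odd for at most $pM/20$ indices $i\in J(c)$. Suppose that some pair $(s_i^{-1},a)$ with $i\leq N$ and $a_i\neq0$ is accepted. Then the decoder takes the first such pair in a fixed order and outputs $\hat\beta=a_i$. Otherwise it outputs $\hat\beta=0$.

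Call a pair $(c,a)$ \emph{true} if $c\in\Lambda$ and $a=a(c)$. Put $\Gamma=\{s_1^{-1},\dots,s_N^{-1}\}$. We have $\hat\beta=\beta(x)$ whenever the following three events occur:
\begin{enumerate}[(E1)]
\item $\Gamma\cap\Lambda\neq\emptyset$;
\item every true pair $(c,a)$ with $c\in\Gamma$ is accepted;
\item every accepted pair $(c,a)$ with $c\in\Gamma$ is true.
\end{enumerate}
Indeed, a true pair $(s_i^{-1},a)$ has $a_i\in\{0,\beta(x)\}$, and $a_i=\beta(x)$ if $i$ is least with $s_i^{-1}\in\Lambda$.

\medskip\noindent\textbf{Step 4.} We estimate the probability of error.

The event (E1) fails with probability $(1-q)^N\leq e^{-L}$.

\begin{claim}\label{miss}
The probability that $x\in X_0$ and {\rm(E2)} fails is $O(q)$.
\end{claim}

\begin{proof}
We have $Nq\leq L+1$. By a union bound over $\Gamma$ and translation invariance, it suffices to prove the following: conditionally on $e\in\Lambda$, the probability that $x\in X_0$ and $(e,a(e))$ is not accepted is $O(q)$.

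Let $\chi_i$ be the indicator that $\Lambda$ misses $\{s_j^{-1}s_i:j<i\}$. These sets are pairwise disjoint, omit $e$, and have $i-1$ elements. So, given $e\in\Lambda$, the $\chi_i$ are independent with means $(1-q)^{i-1}$, and they are independent of $(x,S)$. We can write
\begin{align*}
\sum_i\kappa_i(a(e)_i)={}&\sum_i\big(\chi_i-(1-q)^{i-1}\big)\kappa_i(\beta(s_ix))\\
&+\sum_i\big(f_i-\E(f_i|\cI)\big)(s_ix)+\sum_i\E(f_i|\cI)(x).
\end{align*}
The first two sums are orthogonal, with second moments at most $NC^2$ and $N(C^2+1)$. By \eqref{mean} and Chebyshev's inequality, the probability that $x\in X_0$ and $a(e)\notin\cA$ is at most $N(2C^2+1)q^2/t^2=O(q)$.

The variable $|J(e)|$ is binomial with parameters $M$ and $p$. So it is less than $pM/2$ with probability $O(1/M)=O(q)$.

Finally, if $e\in\Lambda$, $i\leq M$ and $\chi_i=1$, then $y(s_i)=w(a(e),i)$. Hence the number of odd sums is at most $\sum_{i\leq M}1_S(s_i)(1-\chi_i)$. The summands are independent indicators, each with mean at most $pqM\leq p/40$. By Chebyshev's inequality, their sum exceeds $pM/20$ with probability $O(1/M)=O(q)$.
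\end{proof}

\begin{claim}\label{false}
The probability that {\rm(E3)} fails is at most $Ne^{-t/q}$.
\end{claim}

\begin{proof}
Fix $x,\Lambda,S$, so that only $w$ is random. Fix a pair $(c,a)$ that is not true, with $a\in\cA$ and $|J(c)|\geq pM/2$. For $i\in J(c)$, the value $y(s_ic)$ is either a constant or one specific bit $w(a',i')$. In the second case $(a',i')\neq(a,i)$, since equality would give $c=s_i^{-1}s_ic\in\Lambda$ and $a=a(c)$.

Draw an arrow from $i$ to $i'$ when $a'=a$ and $i'\in J(c)$. There are no loops, and each index has at most one outgoing arrow. Thus the cycles are disjoint and have length at least two. Delete one index from each cycle. The remaining $n\geq pM/4$ indices can be ordered so that all arrows between them point backwards. In this order the bit $w(a,i)$ occurs exactly once in the sum $y(s_ic)+w(a,i)$, and it occurs in no earlier sum. So the parities of these $n$ sums are independent fair bits.

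Acceptance requires at most $pM/20\leq n/5$ of them to be odd. By Hoeffding's inequality, this has probability at most
\[
e^{-2(3/10)^2n}\leq e^{-pM/25}\leq e^{-p\delta/(50q)}=e^{-4t/q}.
\]
Now sum over $c\in\Gamma$ and $a\in\cA$, using \eqref{count}.
\end{proof}

By the two claims, we can fix $q$ so small that
\begin{equation}\label{total}
\Pr\big(x\in X_0,\ \hat\beta\neq\beta(x)\big)<\eps'/3.
\end{equation}

\medskip\noindent\textbf{Step 5.} We remove the auxiliary randomness.

The output $\hat\beta$ depends on $\Lambda$ only through $\Lambda\cap W_1$, for a fixed finite set $W_1$. Apply Lemma \ref{simulate} to $W_1$, $q$ and $\eta=\eps'/6$, taking $Z$ independent of $(x,S,w)$. Put $\Lambda(x)=\{g:gx\in Z\}$ and
\[
\alpha'(x)=y_{x,\Lambda(x)}(e).
\]
Since $\Lambda(gx)=\Lambda(x)g^{-1}$, equation \eqref{equiv} gives $\alpha'(gx)=y_{x,\Lambda(x)}(g)$ for all $g$. Hence, for fixed $(Z,w)$, the output of the decoder is an $(\alpha')^S$-measurable partition $\beta_S$. It depends on finitely many coordinates of $S$.

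By \eqref{total}, the expectation over $(Z,w)$ of the left side of \eqref{goal} is less than $\eps'/2$. Moreover, $\alpha'(x)=\alpha(x)$ unless $s_i^{-1}x\in Z$ for some $i\leq M$. So the expectation of $\mu(\alpha'\neq\alpha)$ is at most $Mq\leq\delta$. By Markov's inequality, some $(Z,w)$ satisfies both \eqref{goal} and $\mu(\alpha'\neq\alpha)\leq2\delta$. This proves Theorem \ref{code}.
\end{proof}

\section{Proof of the main Theorems}\label{s:main}

\subsection{Proof of Theorem \ref{main1} and Corollary \ref{fiid}}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (i) is Theorem \ref{zero}. For (ii), let $(A_j)$ be a dense sequence in $\Pi(\cF)$. For $n\geq2$, the set
\[
U_{j,n}=\{\alpha\in\mathbf P_k:\err_{1/n}(A_j,\alpha)<1/n\}
\]
is open by upper semicontinuity and dense by Theorem \ref{code}. Since $\err_p$ is nonincreasing in $p$, a partition $\alpha$ lies in every $U_{j,n}$ exactly when $\err_p(A_j,\alpha)=0$ for all $j$ and $p$. This says that $\Pi(\cF)\subset\cT(\alpha|\cF)$. Now (ii) follows from (i) and Baire's theorem.

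Next, (a) implies (b) by (i). Also (b) implies (c), by Lemma \ref{mart} applied to the indicators of the atoms of $\alpha$. Suppose that (a) fails, and let $\gamma$ be a nontrivial two-set partition measurable with respect to $\Pi$. Choose $\alpha_0$ with $\cT(\alpha_0)=\Pi$ and put $\alpha=\alpha_0\vee\gamma$. For every $p$ and $\PP_p$-a.e.\ $S$, we have $H(\alpha|\alpha^S)\leq H(\alpha|\gamma)=H(\alpha)-H(\gamma)$. So (c) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fiid}]
The shift $[0,1]^G$ is free. In the first case of (F5), its outer Pinsker $\sigma$-algebra is trivial, and so are all its sparse tails by Theorem \ref{main1}(i). In the second case, Theorem \ref{main1}(ii) gives a two-set partition whose sparse tail is the whole $\sigma$-algebra. Sofic groups fall under the first case, because by (F1) a Bernoulli shift over a finite base has Rokhlin entropy equal to the entropy of the base.
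\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Let the system be free and $\cP=\Pi(\cF)$. Theorem \ref{zero} and Lemma \ref{approx} give
\begin{equation}\label{tailP}
\cT(\alpha|\cP)=\cP\quad\text{for every finite partition }\alpha.
\end{equation}
The next lemma rests on the fact that a sparse sample is likely to contain one of many disjoint small sets. Katz and Trevisan \cite{KT} used this fact in their bound for locally decodable codes.

\begin{lem}\label{key}
Let $f\in L^\infty(\mu)$ satisfy $\E(f|\cP)=0$. Let $\mathcal H\subset L^\infty(\mu)$ be finite, $\ell\in\mathbb N$ and $\eps>0$. There is a finite set $K\subset G$ such that
\[
\Big|\int f\,u\prod_{i=1}^{s}h_i\circ g_i\,d\mu\Big|<\eps
\]
whenever $0\leq s\leq\ell$, $h_i\in\mathcal H$, $g_i\in G\setminus K$, and $u$ is $\cP$-measurable with $|u|\leq1$.
\end{lem}

\begin{proof}
By scaling and uniform approximation, we may assume that the members of $\mathcal H$ are bounded by $1$ and measurable with respect to a finite partition $\alpha$. The integral is then at most $\|\E(f|\alpha^T\vee\cP)\|_2$ in absolute value, where $T=\{g_1,\dots,g_s\}$. Call $T\subset G$ \emph{bad} if $|T|\leq\ell$ and this norm is at least $\eps$. The empty set is not bad.

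By \eqref{tailP} and Lemma \ref{mart}, there is $p>0$ with
\[
\int\|\E(f|\alpha^S\vee\cP)\|_2^2\,d\PP_p(S)<\eps^2/2.
\]
The integrand is at least $\eps^2$ when $S$ contains a bad set, so that event has probability less than $1/2$. Given $n$ pairwise disjoint bad sets, $S$ contains one of them with probability at least $1-(1-p^\ell)^n$. Hence $n\leq p^{-\ell}$. Let $K$ be the union of a maximal family of pairwise disjoint bad sets. Then $K$ is finite and meets every bad set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Replace the functions $f_i$ by $\E(f_i|\cP)$ one at a time. This writes $\Delta_n$ as a sum of $r$ terms of the form
\[
v_n=\prod_{i=1}^rh_i\circ g_{i,n},
\]
where the $h_i$ are bounded and independent of $n$, and $\E(h_l|\cP)=0$ for some $l$. We treat each term separately. For $\cP$-measurable $u$ with $|u|\leq1$,
\[
\int u\,v_n\,d\mu=\int h_l\cdot(u\circ g_{l,n}^{-1})\prod_{i\neq l}h_i\circ(g_{i,n}g_{l,n}^{-1})\,d\mu.
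\]
By Lemma \ref{key}, this tends to $0$ uniformly in $u$. Thus $\E(v_n|\cP)\to0$ in $L^1$, and by boundedness also in $L^2$.

Now suppose that the sequences are injective, and let $\eps>0$. Take $K$ from Lemma \ref{key} with $f=h_l$, $\mathcal H=\{h_1,\dots,h_r\}$ and $\ell=2r-1$. We have
\[
\langle v_n,v_m\rangle=\int h_l\prod_{i\neq l}h_i\circ(g_{i,n}g_{l,n}^{-1})\prod_{j=1}^rh_j\circ(g_{j,m}g_{l,n}^{-1})\,d\mu.
\]
For large $n$, the elements $g_{i,n}g_{l,n}^{-1}$ with $i\neq l$ avoid $K$. For each $n$, at most $r|K|$ values of $m$ have $g_{j,m}g_{l,n}^{-1}\in K$ for some $j$. So $|\langle v_n,v_m\rangle|<\eps$ for all but $O(N)$ pairs $n,m\leq N$. Therefore $\limsup_N\|\frac1N\sum_{n\leq N}v_n\|_2^2\leq\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}

\begin{proof}
Case (a) follows from Theorem \ref{main2}. Case (d) reduces to (c) by (F1) and (F3). We treat (b) and (c) together, in two steps.

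\medskip\noindent\textbf{Step 1.} We build a factor that carries all multiple correlations.

Call finitely many sequences $(g_{i,n})_n$ \emph{admissible} if they are spreading and each tends to infinity. Let $\cM$ be the $\sigma$-algebra generated by all weak $L^2$ limits of sequences $\prod_if_i\circ g_{i,n}$, with the $f_i$ bounded and the $(g_{i,n})_n$ admissible. Right translation by a fixed element preserves admissibility, so $\cM$ is invariant.

For spreading sequences and bounded $f_1,\dots,f_r$ with $r\geq2$, we have
\begin{equation}\label{Mchar}
\int\prod_if_i\circ g_{i,n}\,d\mu-\int\prod_i\E(f_i|\cM)\circ g_{i,n}\,d\mu\longrightarrow0.
\end{equation}
Indeed, as in the previous proof, the difference is a sum of terms $\int h_l\,b_n\,d\mu$, where $\E(h_l|\cM)=0$ and $b_n=\prod_{i\neq l}h_i\circ(g_{i,n}g_{l,n}^{-1})$. The sequences occurring in $b_n$ are admissible. So every weak limit point of the bounded sequence $(b_n)$ is $\cM$-measurable, and the term tends to $0$. In particular, the system is mixing of all orders if $\cM$ is trivial.

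\medskip\noindent\textbf{Step 2.} We show that $\cM$ is trivial.

Suppose not, and let $Y$ be the factor given by $\cM$. Let $\varphi$ be one of the generating weak limits, say of $\prod_if_i\circ g_{i,n}$. For bounded $u$, apply \eqref{Mchar} with the extra function $u$ placed along the constant sequence $e$. We get
\[
\int u\varphi\,d\mu=\lim_n\int\E(u|\cM)\prod_i\E(f_i|\cM)\circ g_{i,n}\,d\mu=\lim_n\int u\prod_i\E(f_i|\cM)\circ g_{i,n}\,d\mu.
\]
Thus $\varphi$ is a weak limit of the same kind, formed from functions on $Y$.

In case (b), $Y$ is free. In case (c), $Y$ is mixing, so by (F4) it is a free system for the quotient of $G$ by a finite normal subgroup. Passing to this quotient affects neither admissibility nor Rokhlin entropy. In both cases we may therefore apply Lemma \ref{key} to $Y$ and its own outer Pinsker $\sigma$-algebra $\Pi_Y$. It shows that $\varphi$ is orthogonal to every bounded $f$ on $Y$ with $\E(f|\Pi_Y)=0$. So $\varphi$ is $\Pi_Y$-measurable.

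These functions $\varphi$ generate the $\sigma$-algebra of $Y$. By Lemma \ref{approx}, $Y$ has zero Rokhlin entropy, contrary to the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{main4}}
With Theorem \ref{main2} in hand, we follow the fiberwise argument of \cite{LTZ,Liu}.

\begin{proof}
\textbf{Step 1.} We find a free system $Z$ and an equivariant measurable map $\pi:Z\to X$ that is not measurable with respect to the outer Pinsker $\sigma$-algebra of $Z$.

Under the second hypothesis, take $Z=X$ with the given measure and let $\pi$ be the identity. Under the first, (F2) gives an invariant measure $\mu$ with $h_\Sigma(X,\mu)>0$. Let $Z$ be the product of $(X,\mu)$ with the uniform Bernoulli shift $\{0,1\}^G$, and let $\pi$ be the projection. If $\pi$ were measurable with respect to the outer Pinsker $\sigma$-algebra, Lemma \ref{approx} would show that $Z$ has Rokhlin entropy at most $\log2$. This contradicts $h_\Sigma(Z)>\log2$, which holds by (F1).

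\medskip\noindent\textbf{Step 2.} We pass to pairs of points in the fibers.

Let $(Y,\nu)$ be the outer Pinsker factor of $Z$. Let $m_y$ be the image under $\pi$ of the conditional measure over $y$, and put $\lambda_y=m_y\times m_y$. The set $Y_1$ of those $y$ for which $m_y$ is not a point mass is invariant, and $\nu(Y_1)>0$ by Step 1. For Borel sets $B_0,\dots,B_r\subset X\times X$ we have
\begin{equation}\label{pairs}
\int\Big|\lambda_y\Big(B_0\cap\bigcap_{i=1}^rg_{i,n}^{-1}B_i\Big)-\lambda_y(B_0)\prod_{i=1}^r\lambda_{g_{i,n}y}(B_i)\Big|\,d\nu(y)\longrightarrow0.
\end{equation}
For rectangles, this follows by applying Theorem \ref{main2} in each coordinate to the spreading sequences $e,g_{1,n},\dots,g_{r,n}$. It extends to finite disjoint unions of rectangles by multilinearity. The general case follows by approximation with respect to the invariant measure $\int\lambda_y\,d\nu$.

Choose $\delta>0$ so small that the set $V=\{y:\lambda_y(d>\delta)>\delta\}\subset Y_1$ satisfies $\nu(Y_1\setminus V)<\nu(Y_1)/(2r)$. Then $E_n=\bigcap_ig_{i,n}^{-1}V$ has measure at least $\nu(Y_1)/2$. Along a subsequence, $1_{E_n}$ converges weakly to a function $P\geq0$ with $\int P\,d\nu>0$. Also, for each $j\in\mathbb N$ there is $c_j>0$ with $\lambda_y(d<1/j)\geq c_j$ for all $y$. To see this, partition $X$ into finitely many sets of diameter less than $1/j$ and use the Cauchy--Schwarz inequality.

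\medskip\noindent\textbf{Step 3.} We produce the Cantor set.

Fix $I\subset\{1,\dots,r\}$ and $j,N\in\mathbb N$. Let $B_i=\{d<1/j\}$ for $i\in I$ and $B_i=\{d>\delta\}$ for $i\notin I$. Consider the open set
\[
O_{I,j,N}=\bigcup_{n\geq N}\bigcap_{i=1}^rg_{i,n}^{-1}B_i,
\]
and let $B_0$ be its complement. For $n\geq N$, the first term in \eqref{pairs} vanishes. On $E_n$, the product over $i$ is at least $\min(c_j,\delta)^r$. Hence $\int\lambda_y(B_0)1_{E_n}\,d\nu\to0$, and so $\int\lambda_y(B_0)P(y)\,d\nu(y)=0$.

There are countably many triples $(I,j,N)$. Thus for some $y$ the $G_\delta$ set $R=\bigcap_{I,j,N}O_{I,j,N}$ has $\lambda_y(R)=1$. The choice $I=\emptyset$ shows that $R$ misses the diagonal. So $m_y$ has no atoms, and its support $Q$ is perfect. Since $R$ has full measure, $R\cap(Q\times Q)$ is dense in $Q\times Q$. Now (F6) gives the required Cantor set.
\end{proof}

\end{document}
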